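\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cL}{{\mathcal L}}
\begin{document}
\title{ISOTOPY OF COMPLEX COMBINATORIAL HYPERSURFACES AND NON-ALGEBRAIC REAL PATCHWORKS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Itenberg and Shustin asked three questions about the hypersurfaces that Viro's gluing produces from non-convex subdivisions. We answer the first one affirmatively: in every dimension such a hypersurface is isotopic in $\C P^n$ to an algebraic one. The two real questions have negative answers, even for primitive triangulations. Equivariant isotopy fails for a plane curve of degree $9$. For every $d\ge3$ and $n\ge100d$, some patchwork of degree $d$ in $\R P^n$ does not even have the homology of a nonsingular real algebraic hypersurface of that degree.
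\end{abstract}

\section*{Introduction}

Viro's construction glues a hypersurface out of pieces indexed by the cells of a lattice subdivision of a simplex. The result is isotopic to an algebraic hypersurface when the subdivision is convex. Itenberg and Shustin \cite{IS} performed the gluing for arbitrary subdivisions and called the resulting submanifolds of $\C P^n$ {\it C-hypersurfaces}. They asked the following questions, in which the degree is to be preserved.
\begin{enumerate}
\item {\it Must a C-hypersurface be homeomorphic, or isotopic, to an algebraic one?}
\item {\it Must the real part of a real C-hypersurface be homeomorphic, or isotopic, to that of a real algebraic one?}
\item {\it Must a real C-hypersurface be equivariantly isotopic to an algebraic one?}
\end{enumerate}

On the first question, \cite{IS} gives isotopy for $n=2$, homeomorphism for $n=3$, and isomorphism of homology groups and intersection forms in general. On the real side, C-curves can be made pseudo-holomorphic under broad assumptions \cite{IS2}, and the Renaudineau--Shaw bounds on Betti numbers of primitive patchworks hold without convexity \cite{BLR}. The non-algebraic patchworks known to us are non-algebraic relative to an additional structure: a pencil of lines on a ruled surface (Bertrand and Brugall\'e \cite{BB}), or the three coordinate lines (Orevkov \cite{O2}). We prove the following statements.

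\begin{main}\label{A}
Every C-hypersurface of degree $d$ in $\C P^n$ is taken to a nonsingular algebraic hypersurface of degree $d$ by an ambient topological isotopy. If $n\ge4$, its smoothing is taken there by a smooth ambient isotopy.
\end{main}

\begin{main}\label{B}
There is a real C-curve of degree $9$, built on a primitive triangulation, which is not equivariantly isotopic in $\C P^2$ to a real algebraic curve.
\end{main}

\begin{main}\label{C}
Let $d\ge3$ and $n\ge100d$. Primitive T-hypersurfaces of degree $d$ in $\R P^n$ have at least $2^{2^{n/6-10}}$ isomorphism types of integral homology. Some of these types do not occur for the real part of any nonsingular real algebraic hypersurface in $\R P^n$ of degree at most $n/100$.
\end{main}

Section 1 contains the triangulations needed for Theorem \ref{C}. In section 2 we deduce Theorem \ref{A} from a homotopy characterization of the isotopy class of an algebraic hypersurface. The framework is the surgery of Freedman \cite{F1} and Kreck \cite{Kr}, and the algebra is modelled on the unitary stability arguments of Bass used in \cite{Kr}. For a nontrivial finite fundamental group, Kreck's cancellation theorem requires summands $S^n\times S^n$. The complement of a hypersurface in $\C P^n$ has none, so the main point is to find a substitute.

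Section 3 treats the real case. The obstruction in Theorem \ref{B} is Orevkov's inequality \cite{O1}. He violated it by a pseudo-holomorphic perturbation of three cubics, and we realize the same complex scheme by a patchwork. Theorem \ref{C} is proved by counting, in the spirit of Kalai's comparison of spheres with polytopes \cite{Ka}. As in Newman's work on simplicial complexes \cite{Ne}, the types are distinguished by torsion obtained from repeated doubling.

\begin{remark}
We do not obtain a smooth isotopy for $n=3$, nor an isotopy preserving the coordinate planes. Question 2 restricted to small dimensions, in particular to curves, is not settled here.
\end{remark}

\section{Construction of primitive triangulations}

\subsection{Notations and definitions}

Statements of \cite{IS} are numbered as in its arXiv version. Let $T_d^n\subset\R^n$ be the simplex $\{a_0,\dots,a_n\ge0\}$, where $a_0=d-a_1-\dots-a_n$. The vectors $e_i$ and $e_i-e_j$ are called {\it roots}; they form a totally unimodular system. A lattice simplex is {\it primitive} if its edges at a vertex are part of a lattice basis, and a triangulation is primitive if all its simplices are. The join is denoted by $*$.

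Take a triangulation of $T_d^n$ with signs at its vertices. Reflections extend it to the sphere $S^n=\{|a_0|+\dots+|a_n|=d\}\subset\R^{n+1}$, the $i$-th reflection multiplying the sign of a vertex by $(-1)^{a_i}$. Let $\phi$ be the piecewise-linear interpolation of the signs. The antipodal map multiplies $\phi$ by $(-1)^d$. The image of $\{\phi=0\}$ in $\R P^n$ is the {\it T-hypersurface}. Up to isotopy, it is the real part of the C-hypersurface whose coefficients are the given signs.

\subsection{Extension of triangulations}

The first lemma is a standard device (cf.\ \cite{IV}).

\begin{lemma}\label{slab}
Let $A,B$ be lattice polytopes in adjacent parallel lattice hyperplanes, with all edges parallel to roots. Their convex hull has a subdivision into joins of faces of $A$ and $B$. Any primitive triangulations of $A$ and $B$ induce a primitive refinement of it.
\end{lemma}

\begin{proof}
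Lift $A$ by zero and $B$ by a generic linear function. The cells of the resulting subdivision are joins of faces with independent direction spaces. These spaces are spanned by roots, so the sum of their lattices is saturated. Hence joins of primitive simplices are primitive.
\end{proof}

Cut $T_d^n$ into slabs by the hyperplanes $a_i\in\Z$, for one index $i$. By induction, a primitive triangulation of a slice or of a face extends to $T_d^n$. Likewise one of $T_d^n$ extends to $T_{d+1}^n$.

\begin{lemma}\label{edge}
Let $E=[e_{n+1},e_{n+1}+v]$, where $v=e_1$ or $v=e_1+e_2$. Any primitive triangulation $\tau$ of $T=T_3^n$ extends to a primitive triangulation of $T_3^{n+1}$ containing $\sigma*E$ for all $\sigma\in\tau$ lying in $\{a_1=0\}$ and, in the second case, also for those in $\{a_2=0\}$.
\end{lemma}

\begin{proof}
It suffices to treat the slab $0\le a_{n+1}\le1$. Put $w_0=e_{n+1}$ and $w_l=w_0+2e_l$. Let $T_J$ be the face of $T$ on which $a_j=0$ for $j\in J$. The slab is a prism, divided into the simplices $C_l=T_{0\dots l-1}*[w_0,\dots,w_l]$, $0\le l\le n$.

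In the first case replace $C_0,C_1$ by $T*w_1$ and $T_1*[w_0,w_1]$. In the second case put $c=w_0+v$ and replace $C_0,C_1,C_2$ by
$$T*c,\quad T_1*E,\quad T_2*E,\quad T_{02}*E*w_1,\quad T_{01}*E*w_2 .$$
These simplices arise by coning successively from $c,w_0,w_1,w_2$ over the visible faces. Choose a primitive triangulation of the upper base containing $E$, and refine all the joins. For $T_1*E$ and $T_2*E$ the result is primitive because the corresponding coordinate of $v$ is $1$. In the other joins both direction spaces are spanned by roots.
\end{proof}

\subsection{Independent flips}

Let $k\ge2$. The top simplices of the join of $k$ four-point sets are indexed by $\{0,1,2,3\}^k$. For a subset $\cX$ of these indices, let $K_\cX$ consist of the $(k-2)$-skeleton of the join and the top simplices in $\cX$.

Let $r\ge2k$ and $s\ge0$. Denote the coordinates in $\R^{2r+s}$ by $a_i,a_i'$ $(i\le r)$ and $c_j$ $(r<j\le r+s)$. Let $D$ be the union of faces of $T_3^{2r+s}$ given by $a_ia_i'=0$, $c_j=0$ for all $i,j$. The functions $\xi_i=a_i-a_i'$ identify $D$ with the ball $\{\sum|\xi_i|\le3\}\subset\R^r$.

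\begin{proposition}\label{flips}
For every $\cX$ there is a primitive triangulation of $T_3^{2r+s}$ in which $K_\cX$ is a full subcomplex of $D$ disjoint from $\partial D$.
\end{proposition}

\begin{proof}
(i) Let $\Theta$ be the simplex with vertices $2e_1,\dots,2e_{2k}$. Its section $a_1+a_3+\dots+a_{2k-1}=1$ is a product of two primitive simplices, so all lattice simplices in it are primitive. It contains the simplex $\Pi$ with vertices $e_{2i-1}+e_{2i}$ and the simplex $\Pi'$ with vertices $e_{2i}+e_{2i+1}$, where $1\le i\le k$ and indices are read modulo $2k$. The only affine relation between these $2k$ points says that $\Pi$ and $\Pi'$ have the same barycenter. So their convex hull is full-dimensional in the section and has two triangulations, $\Pi*\partial\Pi'$ and $\partial\Pi*\Pi'$, with the same boundary.

Extend both to the section by coning from the remaining vertices, and then to $\Theta$ by Lemma \ref{slab}, making the same choices. The two primitive triangulations of $\Theta$ differ only in simplices containing $\Pi$ or $\Pi'$. Hence they agree on $\partial\Theta$. Both contain $\partial\Pi$, and only the first contains $\Pi$.

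(ii) Let $\widehat\Theta$ be the simplex with vertices $2e_i,2e_i'$, $i\le2k$. Choosing $e_i$ or $e_i'$ for each $i$ gives $4^k$ faces, which are copies of $\Theta$. The copies of $\Pi$ in them are the top simplices of a join of $k$ four-point sets. Use the first triangulation on the faces indexed by $\cX$ and the second on the others. These choices agree on intersections.

The simplex $\widehat\Theta$ is the join of the union of these faces with the simplex spanned by the points $e_i+e_i'$. The coefficient of $e_i+e_i'$ in this decomposition is $\min(a_i,a_i')$, so the join triangulation is primitive. Finally, $\widehat\Theta$ is a slice of a face of $T_3^{2r+s}$, and the triangulation extends.
\end{proof}

\section{Isotopy of complex C-hypersurfaces}

Theorem \ref{A} is trivial for $d=1$ and is \cite[Corollary 2.5]{IS} for $n=2$. In this section $n\ge3$, $d\ge2$ and $P=\C P^n$.

\subsection{Homotopy characterization}

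\begin{theorem}\label{char}
Let $M\subset P$ be a closed oriented smooth submanifold of codimension $2$, homologous to the Fermat hypersurface $M_0$ of degree $d$. Suppose that
\begin{itemize}
\item the pair $(P,M)$ is $(n-1)$-connected,
\item $\pi_1(P\setminus M)=\Z/d$ and $\pi_i(P\setminus M)=0$ for $1<i<n$,
\item $\chi(M)=\chi(M_0)$.
\end{itemize}
Then $M$ is ambient isotopic to $M_0$, smoothly if $n\ge4$ and topologically if $n=3$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{A}]
We use the following results of \cite[2.6, 2.7, 2.10, 2.13--2.15]{IS}. A C-hypersurface $M$ is isotopic to a smooth submanifold. It is simply connected, has the homology class and Euler characteristic of $M_0$, and $\pi_1(P\setminus M)=\Z/d$. The universal cover of $P\setminus M$ is the affine part of a C-hypersurface in $\C P^{n+1}$. For all large $m$, the preimage of a C-hypersurface under $\Pi_m:[z_i]\mapsto[z_i^m]$ is isotopic, preserving the coordinate planes, to a non-degenerate algebraic hypersurface.

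Take coefficients in any field, and choose $m$ invertible in it. Since $\Pi_m$ is the quotient by a group of exponent $m$, the cohomology of the subsets in question injects into that of their preimages. The complement of an algebraic hypersurface is affine. Hence $H_j(P,M)=H^{2n-j}(P\setminus M)=0$ for $j<n$. The affine part of a non-degenerate hypersurface in $\C P^{n+1}$ is homotopy equivalent to a bouquet of $n$-spheres. Hence the universal cover of $P\setminus M$ has no reduced homology below dimension $n$. The Hurewicz theorem now gives the hypotheses of Theorem \ref{char}.
\end{proof}

\subsection{Quadratic forms of the Fermat hypersurface}

Let $\eta$ be the hyperplane bundle on $\C P^\infty$. A {\it structure} on a manifold is a map to a space $B$, together with a stable isomorphism of the tangent bundle with the pull-back of a bundle $\xi$. We use three types:
\begin{center}
\begin{tabular}{lll}
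type $P$:& $B=\C P^\infty$,& $\xi=(n+1)\eta$;\\
type $M$:& $B=\C P^\infty$,& $\xi=(n+1)\eta-\eta^{d}$;\\
type $W$:& $B=S(\eta^d)=K(\Z/d,1)$,& $\xi=(n+1)\eta$.
\end{tabular}
\end{center}
A transverse section of $\eta^d$ on a manifold of type $P$ has a zero set of type $M$, whose exterior is of type $W$. Conversely, over a manifold $N$ of type $M$, the disc bundle $D(N)$ of $\eta^d$ is of type $P$ and the circle bundle $S(N)$ is of type $W$. All bordisms below carry structures. Let $W_0$ be the exterior of $M_0$.

Let $Z$ be a $2m$-manifold, $m\ge2$, with an $m$-connected structure map. Put $K(Z)=\ker(\pi_m(Z)\to\pi_m(B))$, $\Lam=\Z[\pi_1B]$ and $\eps=(-1)^m$. Since $\pi_{m+1}(B)=0$, each element of $K(Z)$ determines a regular homotopy class of framed immersions. So $K(Z)$ carries Wall's forms $\lam$ and $\mu$ \cite[\S5]{W2}, \cite[\S5]{Kr}. The form $\lam$ is $\eps$-hermitian and linear in the first argument. The form $\mu$ takes values in $\Lam/\{c-\eps\bar c\}$, and
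$$\mu(x+y)=\mu(x)+\mu(y)+\lam(x,y),\quad \mu(cx)=c\bar c\,\mu(x),\quad \lam(x,x)=\mu(x)+\eps\overline{\mu(x)}.$$

We treat two modules simultaneously:
$$V=K(M_0),\ \Lam=\Z,\ t=1,\ \theta=1;\qquad V=K(W_0),\ \Lam=\Z[t]/(t^d-1),\ \theta=1-t.$$
A {\it $\theta$-pair} is a pair $p,q\in V$ with $\mu(p)=\mu(q)=0$ and $\lam(q,p)=\theta$. Such pairs will replace the missing summands $S^n\times S^n$.

\begin{lemma}\label{forms}
The values of $\lam$ on $V$ lie in $\theta\Lam$, and those of $\mu$ have representatives in $\theta\Lam$. Furthermore:
\begin{itemize}
\item if $d\ge4$, then $V$ contains two orthogonal $\theta$-pairs;
\item if $d=3$, then $V$ contains a $\theta$-pair, except that $K(M_0)=-E_6$ for $n=3$;
\item if $d=2$, then $K(M_0)$ is $\pm A_1$ for odd $n$ and finite for even $n$, while $K(W_0)=\Z\delta$ with $t\delta=(-1)^{n+1}\delta$ and $\mu(\delta)=\pm\theta$.
\end{itemize}
\end{lemma}

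\begin{proof}
(i) Setting $t=1$ in the forms of $W_0$ counts intersections in $P$, and $\pi_n(P)=0$. This proves the first assertion. Consequently, to obtain $\theta$-pairs it is enough to find $p_i,q_i$ such that $\lam$ and $\mu$ vanish on the span of the $p_i$, and $(\lam(q_i,p_j))$ is $\theta$ times an invertible matrix. Indeed, one makes that matrix the identity and then corrects the $q_i$ by combinations of the $p_j$.

(ii) Let $\Phi_l=\{z_1^d+\dots+z_l^d=1\}\subset\C^l$, and let $u_i$ multiply $z_i$ by $\exp(2\pi\sqrt{-1}/d)$. By Pham's theorem \cite{Ph}, $H_{l-1}(\Phi_l)$ is generated by one spherical class $\delta$ over the group ring of $\langle u_1,\dots,u_l\rangle$, and
$$x\delta\cdot y\delta=\pm\big(S_l(x,y)-(-1)^lS_l(y,x)\big),$$
where $S_l(x,y)$ is the coefficient of $1$ in $x\bar y\prod(1-u_i)$. Write $S=S_n$.

The affine part of $M_0$ is $\Phi_n$; in this case put $\cL=S$. The universal cover of $P\setminus M_0$ is $\Phi_{n+1}$, with $t=u_1\cdots u_{n+1}$; in this case put $\cL(x,y)=\sum_jS_{n+1}(x,t^jy)t^j$. In both cases $\lam(x\delta,y\delta)=\pm(\cL(x,y)+\eps\overline{\cL(y,x)})$. In the second case, for $x,y$ not involving $u_{n+1}$, expansion of the factor $1-u_{n+1}$ gives
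$$\cL(x,y)=S(x,y)-\eps t\,S(y,x),\qquad \lam(x\delta,y\delta)=\pm\bar\theta\,\cL(x,y).$$

The $u_i$ preserve the Fermat section and change the isomorphism $TP\oplus\C\cong(n+1)\eta$ by constant matrices. So they preserve the structures up to homotopy, and hence preserve $\mu$. Thus $\mu(x\delta)$ and $\pm\cL(x,x)$ are invariant quadratic refinements of the same form. Their difference is additive, invariant and killed by $2$. Therefore $\mu(x\delta)=\pm\cL(x,x)$ whenever the sum of the coefficients of $x$ is even.

(iii) Put
$$\rho=\begin{cases}(u_1+u_2)(1+u_1)(1+u_2),& d\ge4,\\ u_1+u_2+u_3+u_1u_2+u_1u_3+u_2u_3,& d=3,\ n\ge4.\end{cases}$$
The sum of the coefficients is even, $S(\rho,\rho)=0$ and $S(\rho,u_1)=1$. Let $x_i=\rho u_n^{i-1}$ and $y_i=u_1u_n^i$, where $i=1,2$ if $d\ge4$ and $i=1$ if $d=3$. Then
$$S(x_i,y_i)=-1,\qquad S(x_i,x_j)=S(y_i,x_i)=S(x_1,y_2)=S(y_2,x_1)=0.$$
So $p_i=x_i\delta$ and $q_i=y_i\delta$ are as required in (i).

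(iv) Let $n=d=3$. The primitive lattice of a cubic surface is $-E_6$. For $W_0$ take $x=1-tu_1$. Then $\cL(x,x)=2(1+t+t^2)$, which has the form $c+\bar c$, and $\cL(x,u_2)=-1$. So (i) applies to $x\delta$ and $u_2\delta$.

(v) Let $d=2$. Then $W_0$ is the tangent disc bundle of $\R P^n$, and $K(M_0)=H_n(P,M_0)=H^n(\R P^n)$. Together with (ii) this gives everything except $\mu(\delta)$ in $K(W_0)$ for odd $n$. Here $\delta$ is the covering $S^n\to\R P^n$. Push it along the vector field $x\mapsto e_1-\langle e_1,x\rangle x$. The resulting immersion has a single transverse double point, at $x=\pm e_1$, with group element $t$. So the coefficient of $t$ in $\mu(\delta)$, which is a homotopy invariant, is odd. By (i), $\mu(\delta)=1-t$.
\end{proof}

\subsection{Cancellation}

Let $H$ be the hyperbolic plane, with basis $e,f$ such that $\mu(e)=\mu(f)=0$ and $\lam(e,f)=1$. Call an element $x$ {\it hyperbolic} if $\mu(x)=0$ and $\lam(x,y)=1$ for some $y$. Two hyperbolic elements are {\it adjacent} if their product is $\pm t^j$ for some $j$.

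\begin{proposition}\label{conn}
For every $k\ge1$, the graph of hyperbolic elements of $V\perp H^k$ is connected.
\end{proposition}

\begin{proof}
If $\mu(p)=\lam(w,p)=0$ and $\nu\in\Lam$ represents $\mu(w)$, the Eichler transformation
$$E_{p,w}(x)=x+\lam(x,p)w-\eps\big(\lam(x,w)+\nu\lam(x,p)\big)p$$
is an isometry. When $\mu(w)=0$ we take $\nu=0$, unless stated otherwise. Write the module as $U\perp H$, and a hyperbolic element as $x=u+ae+bf$. Then $a$, $b$ and $\lam(u,U)$ generate the unit ideal. For $w\in U$,
\begin{align*}
E_{f,w}&:(u,a,b)\mapsto(u+aw,\ a,\ b-\eps\lam(u,w)-\eps\nu a),\\
E_{e,w}&:(u,a,b)\mapsto(u+\eps bw,\ a-\eps\lam(u,w)-\nu b,\ b).
\end{align*}
These maps, the isometries of $U$, the map $-1$ and the interchange $(e,f)\mapsto(f,\eps e)$ preserve the component containing $e$ and $f$. We call them {\it moves}. It suffices to reach $a=\pm t^j$ or $b=\pm t^j$ by moves.

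Cases (i) and (ii) below are first applied to $\Lam=\Z$, with $V=0$ also allowed. For $V=K(W_0)$, the $H^k$-component of $x$ becomes hyperbolic over $\Z$ at $t=1$, by Lemma \ref{forms}. So the integral result lets us start with $a\equiv1$ and $b\equiv0$ modulo $\theta$.

(i) {\it Let $k=1$, and let $V$ be $0$, $-E_6$, or one of the modules for $d=2$.} For $K(W_0)$ evaluate at $t=-1$, so that $a$ and $b$ are integers.

If $\eps=1$, then $V$ is definite. Each point of $V\otimes\R$ differs from a lattice point by a vector with $|\mu|<1$: the bounds are $1/4$ for $A_1$, $1/2$ for $K(W_0)$, and $2/3$ for $E_6$, whose squared covering radius is $4/3$. If $0<|a|\le|b|$, a move $E_{f,w}$ therefore gives $|ab|=|\mu(u)|<a^2$ and decreases $|b|$. The case $0<|b|\le|a|$ is symmetric. We end with $ab=0$ and $u=0$.

If $\eps=-1$, then $\lam$ vanishes on $V$, so $a$ and $b$ are coprime. Take $(w,\nu)=(0,\pm2)$ over $\Z$, and $(w,\nu)=(\delta,\pm\theta)$ for $K(W_0)$. The moves add $\pm2b$ to $a$, or $\pm2a$ to $b$. We end with $ab=0$ or $|a|=|b|$.

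In both situations one of $a,b$ is $\pm1$. For $K(W_0)$ the congruences modulo $\theta$ are preserved, so $a$ is $1$ or $t$ in $\Lam$.

(ii) {\it The remaining cases with $\Lam=\Z$ or $d\le3$.} Now $U$ contains a $\theta$-pair of $V$ or a hyperbolic pair. Denote it by $p,q$ and put $\kappa=\lam(q,p)\in\{\theta,1\}$. We have $U=\Lam p+\Lam q+\{p,q\}^\perp$. Evaluate in $R=\Z$ if $\Lam=\Z$, and otherwise in $R=\Z[\zeta]$, where $t\mapsto\zeta=\exp(2\pi\sqrt{-1}/d)$. Among the elements reached by moves, take one with $a\equiv1\bmod\theta$ and with $|a|>0$ minimal.

Put $\beta=\lam(u,p)/\kappa\in R$. The moves $E_{f,cq}$ add multiples of $a$ to $\beta$, and so achieve $|\beta|<|a|$. The moves $E_{e,cp}$ can add any multiple of $\theta\beta$ to $a$, preserving the congruence. The lattice $\theta R$ has covering radius at most $1$. So if $\beta\ne0$, we can achieve $0<|a|\le|\beta|$, against minimality. Hence $a$ divides $\beta$ for every minimal element, and the same holds with $p,q$ interchanged.

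We may therefore assume $\lam(u,p)=\lam(u,q)=0$ in $R$. The moves $E_{e,\theta q}$ and $E_{q,w}$, with $w\in U$ orthogonal to $p,q$, then preserve $a$. They turn $\beta$ into $\pm\theta b$ and $\pm\lam(u,w)$, respectively. Since $a$ is prime to $\theta$, it divides $b$ and $\lam(u,U)$. So $a$ is a unit of $R$. Together with $a\equiv1\bmod\theta$, this gives $a=\pm t^j$ in $\Lam$.

(iii) {\it Let $V=K(W_0)$ and $d\ge4$.} Take orthogonal $\theta$-pairs $p_i,q_i$, $i=1,2$. Put $\beta_i=\lam(u,p_i)$, $\gamma_i=\lam(u,q_i)$ and $Q=\Lam q_1+\Lam q_2$. Write $\beta_i=\theta\beta_i'$ with $\beta_i'\in R=\Lam/(1+t+\dots+t^{d-1})$. Let $\Omega$ be the set of maximal ideals of $\Lam$ not containing $\theta$.

We use Bass's stable range theorem \cite[Ch.~V, \S3]{Ba}: over a commutative Noetherian ring of dimension at most $1$, the first two entries of a unimodular row can be made unimodular by adding to them combinations of the other entries.

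{\it Step 1. We arrange that no ideal of $\Omega$ contains $\lam(u,U)$.} The moves $E_{f,w}$ and $E_{e,w}$ with $w\in Q$ preserve the ideal $\mathfrak c=\lam(u,Q^\perp)$, where $Q^\perp$ is taken in $U$. They preserve $a,b$ modulo $\mathfrak c$ and modulo $\theta$, and add arbitrary multiples of $a$ and $b$ to the $\beta_i'$. The row $(\beta_1',\beta_2',a,b)$ is unimodular over $R/\mathfrak cR$. So we can make $(\beta_1',\beta_2')$ unimodular there, which suffices.

{\it Step 2. For a finite set $\Sigma\subset\Omega$, an isometry of $U$ puts $\beta_1$ outside all ideals of $\Sigma$.} Suppose $\beta_1\in\gm\in\Sigma$. We remove this inclusion without creating new ones.

Assume first that some $w\in U$ orthogonal to $p_1,q_1$ satisfies $\lam(u,w)\notin\gm$ and $\nu\gamma_1\in\gm$. Take $c\notin\gm$ lying in all other ideals of $\Sigma$. Then $E_{q_1,\bar cw}$ changes $\beta_1$ by $-\eps\theta c(\lam(u,w)+\bar c\nu\gamma_1)$, as desired. Such a $w$ exists by Step 1 if $\gamma_1\in\gm$, and $w=p_2$ works if $\beta_2\notin\gm$.

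In the remaining case, first apply $E_{q_1,cq_2}$. It adds $c\theta\gamma_1$ to $\beta_2$ and $-\eps\bar c\theta\gamma_2$ to $\beta_1$. We need $c\notin\gm$, and no new ideal of $\Sigma$ may contain $\beta_1$. This excludes at most two residues of $c$ modulo each of finitely many ideals of $\Omega$. Each residue field contains the three distinct elements $0,1,t$, so $c$ exists.

{\it Step 3.} For each $d$-th root of unity $\zeta\ne1$, choose an ideal of $\Omega$ containing the kernel of $t\mapsto\zeta$. Step 2 gives $\beta_1(\zeta)\ne0$ for all these $\zeta$. So only finitely many ideals of $\Omega$ contain $\beta_1$. Let $c$ be a large integer lying in all of them. The move $E_{e,cp_1}$ preserves the conclusion of Step 1 and makes $a$ nonzero at every $d$-th root of unity.

Now only finitely many maximal ideals contain $a$, and they lie in $\Omega$. Step 2, applied to them, makes $(a,\beta_1)$ unimodular. By the stable range theorem, a move $E_{f,w}$ with $w\in Q$ gives $\beta_1\Lam+\beta_2\Lam=\theta\Lam$. Since $a-1\in\theta\Lam$, a move $E_{e,w}$ with $w\in\Lam p_1+\Lam p_2$ gives $a=1$.
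\end{proof}

\subsection{Surgery on cobordisms}

\begin{proposition}\label{surg}
Let $Z_0$ be $M_0$ or $W_0$, of dimension $2m$. Let $X$ be a cobordism of the same type from $Z_0$ to $Z_1$, relative to the boundary. If $Z_1\to B$ is $m$-connected and $\chi(Z_1)=\chi(Z_0)$, then $X$ is bordant, relative to $\partial X$, to an s-cobordism.
\end{proposition}

\begin{proof}
(i) By surgery make $X\to B$ $m$-connected \cite[Proposition 4]{Kr}. Both pairs $(X,Z_i)$ are then $(m-1)$-connected. Handle trading leaves only handles of indices $m$ and $m+1$. By the equality of Euler characteristics there is the same number $k$ of each. The $m$-handles are attached trivially. As $\pi_m(Z_0)\to\pi_m(B)$ is onto, their cores close up to spheres null-homotopic in $B$. So the middle level is $Z=Z_0\,\#\,k(S^m\times S^m)$, and $K(Z)=V\perp H^k$.

Call $x=(x_1,\dots,x_k)$ a {\it system} if its members are the first vectors of $k$ orthogonal hyperbolic pairs in $K(Z)$. The belt spheres of the $m$-handles form a system. By symmetry, so do the attaching spheres of the $(m+1)$-handles.

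(ii) Any $k$ orthogonal hyperbolic pairs are represented by framed embedded spheres whose only intersections are one point in each pair. For $m\ge3$ this is the Whitney trick \cite[\S5]{W2}. For $m=2$, the orthogonal complement of the pairs in $H_2(Z)$ is unimodular and indefinite, with the rank, signature and parity of $H_2(M_0)$. So an isometry of $H_2(Z)$ takes the standard pairs to the given ones. By Wall's theorem \cite{W1}, since $M_0$ is simply connected with indefinite form, every such isometry is induced by a diffeomorphism when $k\ge1$.

(iii) For a system $x$ embedded as in (i) or (ii), let $T_x$ be the trace of the surgery on it. Write $x\sim y$ if $-T_x\cup_ZT_y$ is bordant, relative to the boundary, to an s-cobordism. This is an equivalence relation, since the double of a cobordism is bordant to a cylinder. It suffices to show that all systems are equivalent.

If $(\lam(x_i,y_j))$ is the identity or an elementary matrix, then $-T_x\cup T_y$ is itself an s-cobordism, because this matrix is the differential of its handle complex. (For $m=2$ all the ends are simply connected.) Comparing with a dual system, we see that the class of $x$ is independent of the embedding and is unchanged by the operation
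\begin{itemize}
\item[(a)] add to $x_i$ a multiple of $x_j$, $j\ne i$.
\end{itemize}
It is also unchanged by the operation
\begin{itemize}
\item[(b)] replace $x_i$ by an adjacent element orthogonal to the other $x_j$.
\end{itemize}
Indeed, embed all these elements simultaneously by (ii). The traces of the common spheres cancel up to bordism, and the two remaining handles cancel geometrically.

(iv) We show by induction on $k$ that (a) and (b) connect all systems in $V\perp H^k$. If $y,y'$ are adjacent, then $\{y,y'\}^\perp$ is isometric to both $y^\perp/\Lam y$ and $y'^\perp/\Lam y'$. By Proposition \ref{conn} it is therefore isometric to $V\perp H^{k-1}$. Given a system ending with $y$, operation (a) puts its other members into $\{y,y'\}^\perp$, where they form a system. By induction, all systems ending with $y$ are connected. Operation (b) then replaces $y$ by $y'$, and Proposition \ref{conn} finishes the argument.
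\end{proof}

\subsection{Construction of the isotopy}

\begin{proof}[Proof of Theorem \ref{char}]
(i) The submanifold $M$ is the zero set of a transverse section of $\eta^d$. A generic homotopy from the Fermat section gives a cobordism $N\subset P\times I$ from $M_0$ to $M$, with exterior $X$. Proposition \ref{surg} provides a bordism $Y$ from $N$ to an h-cobordism $N'$. Attach $D(Y)$ to one end of $(P\times I)\times I$ along $D(N)$. This shows that $P\times I$ is bordant to $D(N')\cup S(Y)\cup X$.

Let $W$ be the exterior of $M$. A meridian maps to a generator of $\Z/d$, so $W\to K(\Z/d,1)$ is $n$-connected. Regard $S(Y)\cup X$ as a cobordism from $W_0$ to $S(N')\cup W$, which is homotopy equivalent to $W$. Proposition \ref{surg} replaces it by an s-cobordism $X'$. Thus $P\times I$ is bordant, relative to its ends, to the h-cobordism $C=D(N')\cup X'$.

(ii) This bordism has dimension $2n+2$, and $P$ is the $(2n+1)$-skeleton of $\C P^\infty$. Since the end $C$ is left free, the structure map compresses into $P$ relative to the rest of the boundary. We obtain a normal bordism from the identity of $P\times I$ to a homotopy equivalence $C\to P\times I$. By the surgery exact sequence \cite[\S10]{W2}, they differ by the action of $L_{2n+2}(\Z)$, which is by connected sum with homotopy spheres. Perform the opposite connected sum inside $X'$, which remains an s-cobordism. Now $C$ is diffeomorphic to $P\times I$ relative to both ends.

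(iii) By the s-cobordism theorem $X'$ is a product. So is $N'$: smoothly for $n\ge4$, and topologically for $n=3$, by Freedman's theorem on simply connected five-dimensional h-cobordisms \cite{F2}. The product structure of $N'$ lifts to $D(N')$ and, by uniqueness of collars, extends over $X'$. Hence $(C,N')\cong(P,M_0)\times I$ relative to the initial end.

Together with (ii), this gives a pseudo-isotopy of $P$ from the identity to a map taking $M_0$ to $M$. On a closed simply connected manifold of dimension at least $6$, pseudo-isotopic maps are isotopic, both smoothly \cite{Ce} and topologically \cite{Pe}.
\end{proof}

\section{Non-algebraic real C-hypersurfaces}

\subsection{A curve of degree nine}

An oval is even or odd according to the number of ovals surrounding it. On a dividing (type I) curve of odd degree it is also positive or negative, according to its complex orientation; see \cite[\S3.4]{IS}. Orevkov \cite[Theorem 1.1]{O1} proved that a nonsingular dividing real algebraic curve of degree $2k+1\ge3$ with $l$ ovals satisfies
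\begin{equation}\label{orev}
\#\{\text{positive even ovals}\}+\#\{\text{negative odd ovals}\}+1\ \ge\ \frac{l-k^2+2k}{2}.
\end{equation}
All these data are preserved by equivariant isotopies.

\begin{proof}[Proof of Theorem \ref{B}]
(i) Let $v_i$, $i\in\Z/9$, be the boundary lattice points of the triangle with vertices $(-1,-1)$, $(2,-1)$, $(-1,2)$, in counterclockwise order. Consecutive ones form lattice bases. The triangle $T_9^2$ is the union of nine sectors, with lattice points
$$ab:=(3,3)+av_i+bv_{i+1},\qquad a,b\ge0,\quad a+b\le3.$$
Give $ab$ the sign $(-1)^{a+b}$, and divide each sector into the primitive triangles
$$\begin{array}{lll}
A=[00,10,01],&B=[10,01,02],&C=[10,11,02],\\
D=[10,20,11],&E=[20,11,12],&F=[11,02,12],\\
G=[02,12,03],&H=[20,21,12],&I=[20,30,21].
\end{array}$$
The point $0j$ of a sector is the point $j0$ of the next one, so these data fit together.

(ii) The four reflected copies of a primitive triangle contain three arcs of the curve, one cutting off each vertex. We indicate that vertex by a subscript. Up to an overall sign, the four copies of a sector carry the signs $(-1)^{a+b}$, $(-1)^b$, $(-1)^a$ and $1$. The first copy is in the positive quadrant, and the last contains no arcs. The arcs form the following chains:
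$$\begin{array}{ll}
(-1)^{a+b}:& A_{00};\quad D_{10}C_{10}B_{02};\quad I_{20}H_{20}E_{12}F_{12}G_{02};\\
(-1)^b:& C_{11}D_{11}E_{11}F_{11}\ \text{(closed)};\quad B_{01}A_{01};\quad G_{03};\quad I_{21}H_{21};\\
(-1)^a:& A_{10}B_{10}C_{02}F_{02}G_{12};\quad I_{30};\quad H_{12}E_{20}D_{20}.
\end{array}$$
The first row gives three nested ovals in the positive quadrant. The closed chains give nine empty ovals in other quadrants. The remaining chains join in the order
$$A_{10}B_{10}C_{02}F_{02}G_{12}\;G_{03}\;I'_{30}\;I'_{21}H'_{21}\;H'_{12}E'_{20}D'_{20}\;B_{01}A_{01}\;A'_{10}\cdots,$$
where primes refer to the next sector. They form a single component, the one-sided one. Thus $l=12$.

(iii) By \cite[\S3.4]{IS}, a C-curve is dividing if its pieces have complex orientations which together orient its real part. The result is then a complex orientation. The piece over a primitive triangle is a line, up to a monomial change of coordinates. When folded into the triangle, its three oriented arcs turn around their vertices all counterclockwise or all clockwise.

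Choose the clockwise sense for $C,D,E,F$ and the counterclockwise sense for the other triangles. Two arcs meeting on an interior edge agree if they have the same vertex and the same sense, or different vertices and opposite senses. This holds in every chain above. It also holds for the six junctions between sectors:
$$A_{00}A'_{00},\quad A_{01}A'_{10},\quad B_{02}D'_{10},\quad B_{01}D'_{20},\quad G_{02}I'_{20},\quad G_{03}I'_{30}.$$
Arcs meeting on a coordinate line belong to the same piece and agree automatically. So the curve is dividing.

(iv) The arcs $A_{00}$, $D_{10}$, $I_{20}$ show that the orientations of the nested ovals alternate. Hence there are $\Pi^+=2$ positive injective pairs and $\Pi^-=1$ negative pair. Let $\Lam^\pm$ be the numbers of positive and negative ovals. The Rokhlin--Mishachev formula holds for C-curves \cite[\S3.4]{IS} and reads
$$2(\Pi^+-\Pi^-)+\Lam^+-\Lam^-=l-k(k+1)=-8.$$
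So exactly one oval is positive. It must be the middle oval of the nest, which is also the only odd oval. Inequality (\ref{orev}) would now say $1\ge2$.
\end{proof}

\subsection{Torsion in the homology of T-hypersurfaces}

Let $k\ge8$ and $L=2^{k-7}$, and let $\ell<2^L$ be an odd prime.

\begin{lemma}\label{tors}
For some $\cX$, the torsion subgroup of $H_{k-2}(K_\cX;\Z)$ is $\Z/\ell$.
\end{lemma}

\begin{proof}
A top cycle of $K_\cX$ with coefficients in an abelian group $G$ is a function $\{0,1,2,3\}^k\to G$ which vanishes outside $\cX$ and has zero sum along every coordinate line. A function with zero line sums is freely determined by its values at the words without zeros. Its value at any other word is, up to sign, the sum of its values at the words obtained by replacing the zeros by nonzero letters in all possible ways. So we may regard the zero-free words in $\cX$ as unknowns, and the words with zeros outside $\cX$ as equations.

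List $\{1,2\}^{k-7}$ as $g_0,\dots,g_{L-1}$, with consecutive words differing in one place. Let the {\it tags} $\tau_1,\dots,\tau_7$ be the words of length $7$ with one letter $2$ and six letters $1$. Introduce unknowns $x_j,y_j,y_j'$ with prefix $g_j$. Their tags are $\tau_1,\tau_2,\tau_3$ for even $j$ and $\tau_4,\tau_5,\tau_6$ for odd $j$. Write $\ell=\sum_{j\in J}2^j$, and for $j\in J$ introduce an unknown $w_j$ at $g_j\tau_7$.

Zeros in the suffix can select any nonempty set of tags. The prefix can select one $g_j$, two consecutive ones, or all of them. Hence we can impose exactly the equations
$$x_j+y_j=0,\quad x_j+y_j'=0,\quad y_j+y_j'+x_{j+1}=0,\quad x_j+w_j=0,\quad \sum_{j\in J}w_j=0.$$
They express all unknowns through $x_0$, with $x_j=2^jx_0$, and leave the single condition $\ell x_0=0$. So $H_{k-1}(K_\cX;G)=\{g\in G:\ell g=0\}$ for every $G$. The universal coefficient theorem gives the claim.
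\end{proof}

\begin{proposition}\label{ttors}
If $d\ge3$ and $n\ge6k+2$, then some primitive T-hypersurface $X$ of degree $d$ in $\R P^n$ has an element of order $\ell$ in its integral homology.
\end{proposition}

\begin{proof}
As in \cite{IV}, we detect a cycle by a linking number.

(i) Write $n=3r+2s$ with $r\ge2k$, $s\ge0$, and put $h=r+s$. Start with the triangulation of Proposition \ref{flips} for the complex $K=K_\cX$ of Lemma \ref{tors}. Add coordinates $b_1,\dots,b_h$ one at a time by Lemma \ref{edge}. At step $j$ take $v=e_j+e_j'$ if $j\le r$, and the basis vector of $c_j$ otherwise. We obtain edges $E_j$ and a primitive triangulation of $T_3^n$ containing $\sigma*E_1*\dots*E_h$ for every simplex $\sigma$ of $D$. Extend it to $T_d^n$.

Give the sign $+$ to the vertices of $K$ and to the end of each $E_j$ which is off the $b_j$-axis. Give the sign $-$ to all other vertices. The reflection in $b_j$ changes the signs of both ends of $E_j$. So $E_j$ and its mirror image together have two positive and two negative vertices. Let $\Sigma_+$ be the join over $j$ of the positive pairs, and $\Sigma_-$ that of the negative pairs. Both are $(h-1)$-spheres.

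(ii) Let $z$ be a cycle generating the torsion of $H_{k-2}(K)$. It is nonzero in homology modulo $\ell$. The complement $\R^r\setminus K$ deformation retracts to the full subcomplex $K'$ of $D$ on the negative vertices. By Alexander duality, some cycle $z'$ modulo $\ell$ in $K'$ has nonzero linking number with $z$. The cycles $Z=z*\Sigma_+$ and $Z'=z'*\Sigma_-$ lie in $\{\phi>0\}$ and $\{\phi<0\}$, respectively, in the hemisphere $a_0\ge0$. View this hemisphere as a ball in $\R^n$.

Put $c_j=\min(a_j,a_j')$ for $j\le r$. The coordinates $\xi$ and $(c_j,b_j)$, $j\le h$, give a homeomorphism $\R^n\to\R^r\times(\R^2)^h$, which is linear on the simplices of $Z$ and $Z'$. In the $j$-th plane the positive vertices are $(1,1),(0,-1)$ and the negative ones are $(0,1),(1,-1)$. They alternate around the origin, so their rays can be straightened to the coordinate half-axes.

Then $\Sigma_+$ and $\Sigma_-$ become spheres around the origin in the second and third factors of $\R^r\times\R^h\times\R^h$. If $z=\partial y$ in $\R^r$, with $y$ transverse to $z'$, then $Z=\partial(y*\Sigma_+)$. The chain $y*\Sigma_+$ meets $Z'$ transversally, exactly in $y\cap z'$. Hence $\operatorname{lk}(Z,Z')=\pm\operatorname{lk}(z,z')\ne0$.

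(iii) Let $S_\pm=\{\pm\phi\ge0\}\subset S^n$, and let $\iota$ be the antipodal map. The class of $Z$ in $S_+$ is killed by $\ell$, and it is nonzero by (ii). If $d$ is odd, then $\iota Z$ lies in $S_-$. If $d$ is even, then $d\ge4$, so $\iota Z$ and $Z'$ lie in opposite open hemispheres and are unlinked. In both cases $Z+\iota Z$ is an $\iota$-invariant element of order $\ell$ in
$$H_i(S_+)\oplus H_i(S_-)\cong H_i(\{\phi=0\}),\qquad i=k-2+h.$$
The isomorphism is the equivariant one from the Mayer--Vietoris sequence, as $0<i<n-1$. Since $\ell$ is odd and $\{\phi=0\}\to X$ is a double covering, the image of this element in $H_i(X)$ has order $\ell$.
\end{proof}

\subsection{Comparison with algebraic hypersurfaces}

\begin{proof}[Proof of Theorem \ref{C}]
(i) Take $k=\lfloor(n-2)/6\rfloor$, so that $L>2^{n/6-9}$. A T-hypersurface is a regular cell complex with at most $C=2(4d)^n$ cells. The order of the torsion of $H_i$ divides a nonzero minor of a matrix with entries $0,\pm1$, so it is at most $C!$. Hence it has at most $C^2$ prime divisors.

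There are at least $2^L/L$ odd primes below $2^L$. By Proposition \ref{ttors}, each occurs in the torsion of $H_i$ of some primitive T-hypersurface of degree $d$, with the same $i$. So the number of different groups $H_i$ is at least
$$\frac{2^L}{LC^2}\ \ge\ 2^{L/2}\ \ge\ 2^{2^{n/6-10}}.$$

(ii) We bound the number of algebraic types by means of the discriminant, as in \cite{KO}. Real forms of degree $g\le n/100$ make up a space of dimension
$$N=\binom{n+g}{g}\le275^{n/100}<2^{n/12}.$$
The discriminant $\Delta$ has degree $m=(n+1)(g-1)^n$, and the topology of the real zero set is constant on each component of $\{\Delta\ne0\}$. This open set is homeomorphic to the hypersurface $\{y\Delta=1\}\subset\R^{N+1}$. By Milnor's bound \cite{Mi}, it has at most $(m+1)(2m+1)^N\le n^{n(N+1)}$ components.

Summing over $g$, the binary logarithm of the number of algebraic types is at most $2n\log_2n\cdot2^{n/12}$. This is less than $2^{n/6-10}$ for all $n\ge300$. So some type from (i) is not algebraic.
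\end{proof}

\end{document}
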